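\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\scalar}[1]{\left\langle #1\right\rangle}
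\newcommand{\avg}[2]{\left[ #1\right]_{#2}}

\begin{document}

\title{Isoperimetric Bubbles on $\R^n$ Beyond the Simplex:\\ up to $2n$ Equal Volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sullivan's multi-bubble conjecture, recently proved, identifies the least-perimeter way to enclose and separate $k\le n+1$ volumes in $\R^n$. We solve the equal-volume problem for up to twice as many bubbles in high dimension. For all large $n$ and all $n+\log^3 n\le k\le 2n$, the minimizer is unique, and is a stereographic projection of the Voronoi partition of $\S^n$ generated by $k+1$ vertices of a regular cross-polytope. When $k=2n$, it is the union of the unit balls centered at $\pm e_l/\sqrt2$, divided by flat walls. These minimizers have exactly $k-n$ missing interfaces, and contain points at which $2(k-n)$ bubbles meet like the cones over the facets of a hypercube. In particular, the higher-dimensional analogue of Plateau's laws fails for minimizing clusters, which answers a question of Milman and Neeman.
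\end{abstract}

\section{Introduction}

A \emph{$k$-bubble} is a partition $\Omega=(\Omega_0,\ldots,\Omega_k)$ of $\R^n$, up to null-sets, into cells of finite perimeter, of which $\Omega_1,\ldots,\Omega_k$ have positive and finite volume. The cell $\Omega_0$ is the exterior. The interfaces and the total perimeter are
\[
\Sigma_{ij}:=\partial^*\Omega_i\cap\partial^*\Omega_j,\qquad P(\Omega):=\sum_{0\le i<j\le k}\H^{n-1}(\Sigma_{ij}).
\]
The multi-bubble problem is to minimize $P(\Omega)$ given $V(\Omega):=(|\Omega_1|,\ldots,|\Omega_k|)$.

For $k\le n+1$ the answer is the \emph{standard bubble} proposed by Sullivan \cite[Problem 2]{SM}, a stereographic projection of the Voronoi partition of $\S^n$ generated by a regular simplex. There is no such simplex when $k>n+1$. In this work we show that, for equal volumes in high dimension, its role passes to the cross-polytope, or orthoplex.

\begin{definition}[Orthoplex Bubble]\label{def:orthoplex}
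Let $k=n+r$ with $2\le r\le n$. In $\R^{n+1}$, let $x_0=e_{n+1}/\sqrt2$, and let $x_1,\ldots,x_k$ enumerate
\[
\{\pm e_l/\sqrt2 \;;\; 1\le l\le r\}\ \cup\ \{e_l/\sqrt2\;;\; r<l\le n\}.
\]
Two distinct indices are \emph{antipodal} if $x_j=-x_i$, and \emph{adjacent} otherwise, in which case $|x_i-x_j|=1$. Let $C_i$ be the set of $\theta\in\S^n$ at which $\max_j\scalar{x_j,\theta}$ is attained by $j=i$. An \emph{orthoplex $k$-bubble} is the image of $(C_0,\ldots,C_k)$ under stereographic projection from an interior point of $C_0$, followed by a similarity.
\end{definition}

Projecting from $e_{n+1}$, one obtains the union of the unit balls centered at $x_1,\ldots,x_k\in\R^n$, with every point assigned to its nearest center. For $k=2n$ these cells have equal volumes. For $k<2n$ the volumes are equalized by an exponentially small displacement of the pole.

\subsection{Previously known and related results}

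\begin{itemize}
\item \emph{At most $n+1$ bubbles.} The double-bubble problem in $\R^3$ was solved by Hutchings--Morgan--Ritor\'e--Ros \cite{HMRR}. Milman and Neeman showed in \cite{MN} that minimizers with $k\le n$ are spherical Voronoi clusters, and that they are standard if also $k\le4$. They treated $k=5$ in \cite{MN2}. Wang proved Sullivan's conjecture for all $k\le n$ in \cite{W1}. The last case $k=n+1$ was settled by Wang \cite{W2}, by Lu--Wang--Xia--Zhang \cite{LWXZ}, and in \cite{Crit}. Lu--Wang--Wang--Xia--Zhang \cite{LWWXZ} extended the inequality to manifolds with a lower Ricci bound.
\item \emph{More bubbles.} The published solutions known to us are two-dimensional. They include four equal areas in $\R^2$, by Paolini, Tamagnini and Tortorelli \cite{PTa,PTo}, and twelve equal areas on $\S^2$, by Hales \cite{Hales}.
\item \emph{Singularities.} By Taylor's theorem \cite{Taylor}, the cells of a minimizer in $\R^3$ always meet like the cones over the facets of a regular simplex. Brakke \cite{Brakke} showed that in dimension at least four, the cones over the facets of a hypercube also form an area-minimizing partition. Milman and Neeman \cite{MN2} call a cluster \emph{Plateau} if all of its singularities are simplicial, and raise the question of whether minimizing clusters must be Plateau.
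\end{itemize}

\subsection{Main results}

Let $\omega$ denote the volume of the unit ball in $\R^n$. Let $g(\sigma)$ denote the volume of the intersection of two unit balls whose centers are at distance $\sigma$, and set $g:=g(1)$. Up to a factor polynomial in $n$, $g$ equals $(3/4)^{n/2}\omega$, and $\sqrt{3/4}=0.8660\ldots$

\begin{theorem}[Orthoplex Bubbles are Uniquely Minimizing]\label{thm:main}
There is an $n_0$ so that the following holds whenever $n\ge n_0$ and $n+\log^3n\le k\le 2n$. There exists an orthoplex $k$-bubble $\OO$ with $V(\OO)=(\omega,\ldots,\omega)$ such that every $k$-bubble $\Omega$ with these volumes satisfies
\[
P(\Omega)\ge P(\OO).
\]
Equality holds only if $\Omega$ coincides with $\OO$ up to an isometry, relabeling and null-sets. Moreover,
\begin{equation}\label{eq:value}
P(\OO)=kn\omega-\Big(\tbinom k2-(k-n)\Big)g+O(0.83^n\omega).
\end{equation}
\end{theorem}

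By scaling, this covers any common volume. At the point of $\S^n$ in the direction of $-\sum_{l>r}e_l$, exactly the $2r$ cells which have an antipode come together. Since stereographic projection is conformal, we deduce:

\begin{corollary}[Minimizers need not be Plateau]
For $n,k$ as above and $r=k-n$, the minimizing $k$-bubble of equal volumes has a point whose blow-up is the product of $\R^{n-r}$ with the partition of $\R^r$ into the $2r$ cones over the facets of a cube.
\end{corollary}

\begin{remark}
Some lower bound on $r$ is needed, since for $r=2,3$ this cone is not minimizing \cite{Taylor}. We do not determine the minimizers for $n+2\le k<n+\log^3n$, for $k>2n$, or for unequal volumes, and we have not computed $n_0$.
\end{remark}

\subsection{Method of proof and comparison with previous approaches}

The approaches of \cite{W2,LWXZ,LWWXZ} compare a cluster with a family of standard bubbles which realizes all volumes. No such family is available here, and the reflection symmetry used in \cite{MN} is not guaranteed. We proceed as follows, without using the existence or regularity of minimizers.

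\begin{enumerate}[(1)]
\item Give $\Sigma_{ij}$ the surface tension $|x_i-x_j|$, for any finite configuration $x$ in a Euclidean space. Section \ref{sec:weighted} bounds the resulting weighted perimeter from below. The method of that section is not ours. It is the Schwarz lemma of \cite{LWWXZ}, stated there for equal tensions and $k\le n+1$, combined with the removal of fluxes by skew matrices from \cite{W2}. We include a proof because we need arbitrary tensions and any number of cells. Varying the tensions as a tool goes back to Lawlor \cite{Lawlor}.
\item In high dimension the cells of a good competitor are exponentially close to balls, and each pair of balls saves at most about $g$, as sticky spheres would (compare the planar limit in \cite{DelNin}). In Section \ref{sec:centers} we vary the tensions to show that almost all distances between centers are close to $1$. A rank argument, akin to Rankin's orthoplex bound \cite{Rankin}, then produces $r$ antipodal pairs.
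\item For the configuration of Definition \ref{def:orthoplex}, the inequality of the first step is sharp. However, it charges $\sqrt2$ rather than $1$ for antipodal interfaces, so we must show that these are absent. This is delicate, because antipodal cells of $\OO$ do meet along its singular set. In Sections \ref{sec:stability} and \ref{sec:contact} we bound the misplaced part of each cell from above by $n^C$ times the antipodal area, and from below by $e^{c\sqrt r}$ times that area.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and external results}

Throughout, $n$ is large and $m:=n-1$. The letters $c,C$ denote positive absolute constants. We write $A\lesssim B$ if $A\le n^CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. A quantity is \emph{negligible} if it is $O(e^{-cn})$. The ball of radius $\varrho$ about the origin is $B_\varrho$, and $\n_{ij}$ is the unit normal to $\Sigma_{ij}$ pointing into $\Omega_j$.

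Besides the basic theory of sets of finite perimeter \cite{Maggi} and the isoperimetric inequalities on $\R^n$ and $\S^n$, we use two results.
\begin{itemize}
\item (Figalli--Maggi--Pratelli \cite[Theorem 1.1]{FMP}.) If $|U|=\omega$, there is a unit ball $B$ with $|U\triangle B|^2\lesssim\omega\,(P(U)-n\omega)$.
\item (Borell \cite{Borell}, Brascamp--Lieb \cite{BL}.) If $\varphi>0$ is convex on a convex set $K\subset\R^a\times\R^b$ and $N>b$, then $w\mapsto\big(\int_{\{y;\,(w,y)\in K\}}\varphi(w,y)^{-N}dy\big)^{-1/(N-b)}$ is convex.
\end{itemize}

\subsection{Conformal metrics}

A \emph{configuration} is a tuple $x=(x_0,\ldots,x_k)$ of distinct points in some $\R^d$, no three of them collinear. Its tensions and weighted perimeter are
\[
\sigma_{ij}:=|x_i-x_j|,\qquad P_x(\Omega):=\sum_{i<j}\sigma_{ij}\H^{n-1}(\Sigma_{ij}).
\]
Let $\HH=\{X=(z,t)\;;\;z\in\R^n,\ t>0\}$ be hyperbolic $(n+1)$-space, with Laplacian $\Delta=t^2(\Delta_z+\partial_t^2)-mt\partial_t$. Put
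\[
\lambda_X(y):=\frac{2t}{t^2+|y-z|^2},\qquad d\mu_X:=\frac{\lambda_X^n\,dy}{|\S^n|}.
\]
Let $\zeta_X(y)$ be the unit vector at $X$ pointing towards $y$. Then $\zeta_X$ identifies the metric $\lambda_X|dy|$ with the unit sphere. The normalized volumes and perimeter of $\Omega$ in this metric,
\[
v_i(X):=\mu_X(\Omega_i)\quad(1\le i\le k),\qquad p(X):=\frac1{m|\S^n|}\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\lambda_X^m\,d\H^{n-1},
\]
satisfy $\Delta v_i=0$, $\nabla v_i=n\int_{\Omega_i}\zeta_X\,d\mu_X$ and $(\Delta+m)p=0$. For a function $f$ on $\HH$, set
\[
\avg{f}{t}:=\frac{n-2}{t}\int_{\R^n}f(z,t)\,dz .
\]
For fixed $y$ we have $\int\lambda_X(y)^ndz=|\S^n|$ and $\avg{\lambda_X(y)^m}{t}=m|\S^n|$. Hence $\avg{p}{t}=P_x(\Omega)$ for every $t$. Passing to polar coordinates, we see that
\begin{equation}\label{eq:tail}
\text{the region $|z-y|>3t/2$ contributes a negligible fraction of }\textstyle\int\lambda_X(y)^m\,dz .
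\end{equation}

\subsection{The model profile}

Let $Y=Z/s$, where $Z$ is a standard Gaussian vector in $\R^d$ and $s$ is the norm of an independent standard Gaussian vector in $\R^n$. Its density $\rho$ is proportional to $(1+|y|^2)^{-(n+d)/2}$. Nothing below depends on the choice of the ambient $\R^d$.

Put $\xi_i(y):=\scalar{x_i-x_0,y}$. Vectors $\kappa\in\R^k$ are extended by $\kappa_0=0$. We write $\kappa_{ij}=\kappa_i-\kappa_j$ and $\ee_{ij}=\ee_i-\ee_j$, where $\ee_1,\ldots,\ee_k$ is the standard basis of $\R^k$ and $\ee_0=0$. Let $A_i(\kappa)\subset\R^d$ be the polyhedron on which $\xi_i-\kappa_i$ is maximal, and define
\[
F(\kappa):=\EE\max_{0\le i\le k}(\xi_i(Y)-\kappa_i),\qquad I(v):=\inf_\kappa\,\big(F(\kappa)+\scalar{\kappa,v}\big).
\]
The function $F$ is convex, $-\partial_iF=\PP(Y\in A_i)$, and
\[
L:=\nabla^2F=\sum_{i<j}L_{ij}\,\ee_{ij}\otimes\ee_{ij},\qquad L_{ij}:=\frac1{\sigma_{ij}}\int_{A_i\cap A_j}\rho\,d\H^{d-1}.
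\]
When all $A_i$ have positive measure, their adjacency graph is connected, so $L>0$. Thus if $v_i>0$ and $\sum v_i<1$, the infimum is attained at a unique $\kappa(v)=\nabla I(v)$. Moreover, $I(v)$ is the maximum of $\sum_i\int_{A_i}\xi_i\,\rho$ over all disjoint sets $A_i$ of probabilities $v_i$. Since no three points are collinear, $\kappa(v)$ and the facet integrals depend continuously on $(x,v)$. If $x$ is affinely independent, the $A_i(\kappa)$ are translates of fixed cones, and $F$ is smooth.

For $k=1$ and $\sigma_{01}=1$ we write $I_1$. As $Y_1$ is the cotangent of the polar angle of a uniform point on $\S^n$, $m|\S^n|I_1$ is the isoperimetric profile of $\S^n$. Explicitly,
\[
\beta(\kappa):=\PP(Y_1>\kappa),\qquad h(\kappa):=I_1(\beta(\kappa))=c_n(1+\kappa^2)^{-m/2},\quad c_n\asymp1,
\]
and $\beta(\kappa)\asymp(1+\kappa^2)^{-n/2}$ for $\kappa\ge1$.

As $\lambda\to0$, the law of $\lambda Y$, multiplied by $|\S^n|\lambda^{-n}$, increases to the measure $\tau$ with density proportional to $|y|^{-n-d}$ and $\tau\{y_1>1\}=\omega$. Consequently
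\begin{equation}\label{eq:limit}
m|\S^n|\lambda^{-m}\,I\Big(\frac{\lambda^n}{|\S^n|}(V+o(1))\Big)\longrightarrow I^\R_x(V),
\end{equation}
where, with the maximum taken over disjoint sets with $\tau(A_i)=V_i$,
\[
I_x^\R(V):=m\max\sum_i\int_{A_i}\xi_i\,d\tau=m\min_\kappa\Big(\int\max_{0\le i\le k}(\xi_i-\kappa_i)\,d\tau+\scalar{\kappa,V}\Big).
\]

\begin{lemma}\label{lem:PDE}
Let $G(\kappa):=(\scalar{x_i-x_0,x_j-x_0}+\kappa_i\kappa_j)_{1\le i,j\le k}$. Then $\tr(LG)=m\,(F-\scalar{\kappa,\nabla F})$.
\end{lemma}
\begin{proof}
Let $\phi(\kappa)=\EE\max_i(\xi_i(Z)-\kappa_i)$, so that $F(\kappa)=\EE\,\phi(s\kappa)/s$. The heat equation for $\sqrt t\,\phi(\kappa/\sqrt t)$ reads $\tr(G(0)\nabla^2\phi)=\phi-\scalar{\kappa,\nabla\phi}$. Let $q(s)$ be the value of this function at $s\kappa$. Then $\tr(LG(0))=\EE\,sq$, $\scalar{L\kappa,\kappa}=-\EE\,q'$ and $F-\scalar{\kappa,\nabla F}=\EE\,q/s$. Integration by parts against $s^me^{-s^2/2}$ gives $\EE(sq-q')=m\,\EE\,q/s$.
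\end{proof}

\subsection{Conformally flat clusters}\label{subsec:flat}

Let $x$ be a configuration in $\R^{n+1}$, and let $\theta:\R^n\cup\{\infty\}\to\S^n$ be a M\"obius map, with $|d\theta|=|dy|/u$. Put
\[
f_i:=\scalar{x_i,\theta},\qquad M:=\max_if_i,\qquad \OO_i:=\{f_i=M\},
\]
and suppose that $\OO$ is a $k$-bubble. For example, given $o_i\in\R^n$ with $|o_i|^2=1-b^2$, $b>0$, take
\begin{equation}\label{eq:stereo}
x_i=(o_i,0),\qquad x_0=(0,b),\qquad\theta(y)=\frac{(2by,\ |y|^2-b^2)}{|y|^2+b^2}.
\end{equation}
Then $u\,(f_i-f_0)=\frac12(1-|y-o_i|^2)$, so $\OO$ consists of unit balls divided by flat walls.

For an arbitrary $k$-bubble $\Omega$, define its \emph{gap} $\gamma\ge0$ and its \emph{excess} $\E\ge0$ relative to $\OO$ by
\[
\gamma:=M-f_i\ \text{ on }\Omega_i,\qquad \E:=\sum_{i<j}\big(\sigma_{ij}-\scalar{x_j-x_i,\n_{ij}}\big)\,\H^{n-1}|_{\Sigma_{ij}} .
\]
Here $\n_{ij}$ is regarded, by means of $\theta$, as a unit tangent vector to $\S^n$. Each $X\in\HH$ corresponds to a point $(X_0,X')$ of the hyperboloid $X_0^2-|X'|^2=1$, so that $1/(u\lambda_X)=\ell:=X_0-\scalar{X',\theta}$.

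\begin{lemma}\label{lem:flat}
For every $\Omega$ and $X$,
\begin{equation}\label{eq:excess}
m\,\big(p(X)-I(v(X))\big)\ge\frac1{|\S^n|}\int\lambda_X^m\,d\E-\int(mX_0+\ell)\,\gamma\,d\mu_X .
\end{equation}
For $\Omega=\OO$ we have $p=I(v)$ and $P_x(\OO)=I^\R_x(V(\OO))$, and $\kappa=\kappa(v(X))$ satisfies
\begin{equation}\label{eq:scores}
\lambda_X\,u\,(f_i-f_0)=-\scalar{\nabla\kappa_i,\zeta_X}-\kappa_i .
\end{equation}
\end{lemma}
\begin{proof}
Take $d=n+1$ and write $Y+X'=X_0e^{2a}\theta$. The joint density of $(a,\theta)$ is proportional to $e^a(\ell+2X_0\sinh^2a)^{-n-1/2}$. Symmetrize in $a$, use $\cosh3a=(1+4\sinh^2a)\cosh a$, and substitute $w=\sinh a$. We find that $\theta$ has density proportional to $\ell^{-n}$, which is the law $\mu_X$, and that $\EE(|Y+X'|\mid\theta)=X_0+\ell/m$. So for $\kappa_i:=-\scalar{x_i-x_0,X'}$,
\[
\PP(Y\in A_i(\kappa))=\mu_X(\OO_i),\qquad mF(\kappa)=\int(mX_0+\ell)(M-f_0)\,d\mu_X .
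\]
On $\S^n$ we have $-\dv\big(\ell^{-m}\nabla(f_i-f_0)\big)=\ell^{-n}\big((mX_0+\ell)(f_i-f_0)+m\kappa_i\big)$. Integrating over $\Omega_i$ and summing, we see that $m\,(p-F(\kappa)-\scalar{\kappa,v})$ equals the right-hand side of (\ref{eq:excess}). This proves (\ref{eq:excess}).

For $\Omega=\OO$, the gap and excess vanish and $\kappa=\kappa(v)$, so $p=I(v)$. Letting $t\to\infty$ and using (\ref{eq:limit}) gives the formula for $P_x(\OO)$. Finally, (\ref{eq:scores}) follows from the identity $(1,\theta)/\ell=X+\zeta_X$ in the hyperboloid model.
\end{proof}

\section{An isoperimetric inequality with Euclidean tensions}\label{sec:weighted}

Given a configuration $x$ and a measurable partition with cells of positive measure, regard $\kappa=\kappa(v(X))$ as a function on $\HH$. Define
\[
\Gamma:=(\scalar{\nabla\kappa_i,\nabla\kappa_j})_{1\le i,j\le k},\qquad D:=mI(v)-\tr(L\Gamma),\qquad s_{ij}:=|\nabla\kappa_{ij}|^2-\kappa_{ij}^2-\sigma_{ij}^2,
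\]
\begin{equation}\label{eq:R}
R:=\sum_{0\le i<j\le k}\frac{s_{ij}^2}{\sigma_{ij}(\sigma_{ij}^2+\kappa_{ij}^2)}\int_{A_i\cap A_j}\frac{(n+d)\,\rho}{1+|y|^2}\,d\H^{d-1}.
\end{equation}
Note that $\nabla v=-L\nabla\kappa$.

\begin{proposition}[Schwarz Lemma]\label{prop:schwarz}
We have $D\ge0$, and in the sense of distributions
\[
(\Delta+m)I(v)=D,\qquad(\Delta-n-1)D\le-R .
\]
\end{proposition}
\begin{proof}
By continuity we may assume that $x$ is affinely independent, with $d=k$. Replacing $v$ by a convex combination with an interior point, we may also assume that it takes values in a compact subset of the open simplex. The formula for $(\Delta+m)I(v)$ is the chain rule.

Let $F_3,F_4$ be the third and fourth derivatives of $F$, and let $|\cdot|_L$ be the norm defined by $L$. Put $S:=\Gamma-G$ and $\alpha:=-L^{-1}F_3(S)$. By Lemma \ref{lem:PDE}, $D=-\tr(LS)$.

\smallskip
\emph{Step 1: a Bochner formula.} Differentiating Lemma \ref{lem:PDE} once and twice,
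\[
F_3(G)=-(n+1)L\kappa,\qquad F_4(G)=-(n+3)F_3(\kappa)-(n+1)L .
\]
Harmonicity of $v$ means $L\Delta\kappa=-F_3(\Gamma)$, that is, $\Delta\kappa=(n+1)\kappa+\alpha$. Let $e:=\tr(L\Gamma)$. We compute $\Delta e$, using $\mathrm{Ric}=-n$ and eliminating $\nabla\Delta\kappa$ by the derivative of $L\Delta\kappa=-F_3(\Gamma)$. The terms of the form $F_3(\nabla\kappa,\nabla\kappa,\nabla^2\kappa)$ cancel, leaving
\[
\Delta e=-F_4(\Gamma,\Gamma)+|\Delta\kappa|_L^2+2|\nabla^2\kappa|_L^2-2ne\ \ge\ -F_4(\Gamma,\Gamma)+\tfrac{n+3}{n+1}|\Delta\kappa|_L^2-2ne .
\]
Furthermore,
\[
F_4(\Gamma,\Gamma)-F_4(S,S)=F_4(G,\Gamma+S)=(n+3)\scalar{L\kappa,(n+1)\kappa+2\alpha}-(n+1)(e-D).
\]
Since $\Delta D=-me-\Delta e$, we obtain
\begin{equation}\label{eq:bochner}
(\Delta-n-1)D\le F_4(S,S)-\tfrac{n+3}{n+1}|\alpha|_L^2 .
\end{equation}

\emph{Step 2: removing the fluxes.} For a skew matrix $K$, let $\partial^{ij}$ denote differentiation in $\kappa$ in the direction $(S+K)\ee_{ij}$. By the symmetry of $F_3$ and $F_4$,
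\begin{equation}\label{eq:facets}
F_3(S)=\sum_{i<j}(\partial^{ij}L_{ij})\,\ee_{ij},\qquad F_4(S,S)=\sum_{i<j}(\partial^{ij})^2L_{ij}.
\end{equation}
We claim that $K$ and $a\in\R^k$ can be chosen so that $\partial^{ij}L_{ij}+a_{ij}L_{ij}=0$ for all $i<j$. By (\ref{eq:facets}), necessarily $a=\alpha$.

This is a square linear system, so it is enough to prove uniqueness when $S=0$. In that case $a=0$. Extend $K$ by a zero row and column of index $0$, and let $\kappa_0$ vary too, so that $\sum_{l=0}^k\partial_lL_{ij}=0$. The equations become
\[
\sum_{l\ne i,j}(K_{ij}+K_{jl}+K_{li})\,\partial_lL_{ij}=0 .
\]
For distinct $i,j,l$, the number $\partial_lL_{ij}=-\partial_i\partial_j\partial_lF$ is symmetric and positive. Multiplying by $K_{ij}$ and summing gives $\sum_{i<j<l}(K_{ij}+K_{jl}+K_{li})^2\,\partial_lL_{ij}=0$. The triples containing $0$ now show that $K=0$.

\smallskip
\emph{Step 3: one facet at a time.} Projecting $A_i\cap A_j$ onto $(x_i-x_j)^\perp$, we write $L_{ij}(\kappa)=\Lambda(\kappa,b)$ at $b=(1+\kappa_{ij}^2/\sigma_{ij}^2)^{1/2}$. Here $\Lambda(\kappa,b)$ is a constant multiple of the integral of $(b^2+|y'|^2)^{-(n+d)/2}$ over a $(d-1)$-dimensional polyhedron, given by inequalities which are linear in $(\kappa,y')$. By Borell--Brascamp--Lieb, $\Lambda^{-1/(n+1)}$ is jointly convex. Since $\partial^{ij}\kappa_{ij}=s_{ij}$, we have $(\partial^{ij})^2b=s_{ij}^2/(\sigma_{ij}^2b^3)$, and therefore
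\[
(\partial^{ij})^2L_{ij}\le\frac{n+2}{n+1}\,\frac{(\partial^{ij}L_{ij})^2}{L_{ij}}+\frac{s_{ij}^2}{\sigma_{ij}^2b^3}\,\partial_b\Lambda .
\]
Summing and using Step 2, $F_4(S,S)\le\frac{n+2}{n+1}|\alpha|_L^2-R$. Together with (\ref{eq:bochner}), this proves the differential inequality.

Finally, $D$ is bounded, and $(\Delta-n-1)\cosh\varrho=0$ for the distance $\varrho$ from a point. So $D+\eps\cosh\varrho$ attains its minimum, which cannot be negative. Hence $D\ge0$.
\end{proof}

\begin{theorem}\label{thm:weighted}
For every configuration $x$ and every $k$-bubble $\Omega$, we have $I(v)\le p$ on $\HH$. Moreover, $J_x(t):=\avg{I(v)}{t}$ satisfies
\begin{equation}\label{eq:chain}
P_x(\Omega)\ge J_x(t)\ge I_x^\R(V(\Omega))\qquad\forall t>0 .
\end{equation}
\end{theorem}
\begin{proof}
Fix $X_*\in\HH$, and let $\bar I(\varrho),\bar p(\varrho)$ be the averages of $I(v),p$ over the sphere of radius $\varrho$ about $X_*$. Since $(\Delta+m)I(v)\ge0=(\Delta+m)p$, the Wronskian $\sinh^n\!\varrho\,(\bar I'\bar p-\bar I\bar p')$ is non-negative. So $\bar I/\bar p$ is non-decreasing, and it is enough to show that its limit is at most $1$.

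Draw $y\in\bigcup\Sigma_{ij}$ with density proportional to $\sigma_{ij}\lambda_{X_*}^m$, and then $X$ on the sphere with density proportional to $\lambda_X(y)^m$. Then $\bar I/\bar p$ is the expectation of $I(v(X))/p(X)$. This ratio is bounded, because $I(v)\le\sum_i\sigma_{0i}I_1(v_i)$ and by the isoperimetric inequality on $\S^n$. The angle $\varphi$ between $X$ and $y$, seen from $X_*$, has density proportional to $\sin^m\!\varphi\,(\cosh\varrho-\sinh\varrho\cos\varphi)^{-m}$. Thus $e^\varrho\varphi$ is tight, and $X\to y$ non-tangentially in probability.

At almost every $y\in\Sigma_{ij}$, the cluster blows up to two half-spaces, for which $I(v)=p$. Under blow-up, $v$ converges and $p$ is lower semi-continuous. So the non-tangential upper limit of $I(v)/p$ is at most $1$, and Fatou's lemma yields $I(v)\le p$ at $X_*$.

Integrating in $z$ gives $J_x\le P_x(\Omega)$. Integrating the first equation of Proposition \ref{prop:schwarz} against cutoffs in $z$ gives
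\begin{equation}\label{eq:ODE}
t^2J_x''-(m-2)\,tJ_x'=\avg{D}{t}\ge0
\end{equation}
in the sense of distributions. So $J_x$ is a bounded convex function of $t^{m-1}$, and hence non-increasing. For $X=(tz,t)$ with $z$ fixed and $t\to\infty$, we have $v=\lambda_X(0)^n(V(\Omega)+o(1))/|\S^n|$. By (\ref{eq:limit}) and Fatou's lemma, $J_x(\infty)\ge I_x^\R(V(\Omega))$.
\end{proof}

\section{The model profile at equal volumes}\label{sec:model}

From now on $k=n+r$ with $\log^3n\le r\le n$, and $V_0:=(\omega,\ldots,\omega)$. A configuration is \emph{admissible} if $\sigma_{0i}=1$ and $1-\frac1n\le\sigma_{ij}\le\frac32$ for all $1\le i<j\le k$. In this case the average of two of the vectors $x_i-x_0$ has squared norm at most $\frac34+\frac1n$, and the average of three has squared norm at most $\frac23+\frac1n$. All of our estimates on double and triple overlaps of half-spaces $\{\xi_i>\kappa_i\}$ are obtained by averaging their inequalities. Note that $\sqrt{2/3}<0.817$, and that $\tau\{\scalar{w,\cdot}>\kappa\}=\omega(|w|/\kappa)^n$.

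\begin{lemma}\label{lem:expansion}
If $x$ is admissible, then $I_x^\R(V_0)=kn\omega-\sum_{1\le i<j}g(\sigma_{ij})+O(0.83^n\omega)$, and the optimal $\kappa$ satisfies $\kappa_i=1+O(0.87^n)$.
\end{lemma}
\begin{proof}
By homogeneity, the expression to be minimized equals $\tau\{\max_i\xi_i>1\}+km\omega$ at $\kappa=(1,\ldots,1)$. Polar coordinates in the plane give $\tau\{\xi_i>1,\xi_j>1\}=g(\sigma_{ij})$. So by inclusion-exclusion this value is as asserted. The gradient at this point is $O(0.87^n\omega)$.

At the optimum, $\omega=\tau(A_i)\le\omega\kappa_i^{-n}$ for all $i$, while $\omega\ge\omega\kappa_i^{-n}(1-0.87^n)$ for the smallest $\kappa_i$. This proves the bound on $\kappa$. By convexity, the minimum is within $O(0.76^n\omega)$ of the value at $(1,\ldots,1)$.
\end{proof}

\begin{lemma}[An additional cell]\label{lem:new}
Let $x$ be the configuration of Definition \ref{def:orthoplex}. Let $x^+$ be obtained by adding a multiple $x_{k+1}$ of $e_{n+2}$ at distance $0.99$ from all of $x_0,\ldots,x_k$. If $w_i\ge0$ and $w=\sum_iw_i\le0.95^n\omega$, then
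\[
I^\R_{x^+}(\omega-w_1,\ldots,\omega-w_k,w)\ge I_x^\R(V_0)+w .
\]
\end{lemma}
\begin{proof}
Start from the optimal sets $A_i$ for $I_x^\R(V_0)$. Remove from $A_i$ a subset of measure $w_i$ on which $\xi_i\le1.001$. The set $\{\xi_{k+1}>1.002\}$ has measure at least $0.98^n\omega$, and it meets $A_1\cup\ldots\cup A_k$ in measure $O(0.87^n\omega)$. Choose $A_{k+1}$ of measure $w$ in its remaining part. The value increases by at least $0.001\,mw$.
\end{proof}

We can now construct $\OO$. Take $\theta$ as in (\ref{eq:stereo}) with $b=1/\sqrt2$. If $r<n$, compose it with the rotation through an angle $a$ in the plane spanned by $e_{n+1}$ and $\sum_{r<l\le n}e_l$. The ball $\{f_i>f_0\}$ then has curvature $\cos a$ if $i$ has an antipode, and $\cos a-\sin a/\sqrt{n-r}$ otherwise. By symmetry, cells of the same kind have equal volumes. For $|a|\le0.9^n$, each cell differs from its ball by a volume $O(0.87^n\omega)$. The intermediate value theorem therefore gives such an $a$ for which all volumes agree, and a negligible dilation makes them equal to $\omega$.

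Henceforth $\OO,\theta,u,f_i,M$ refer to this bubble. Its centers and radii are negligibly close to $x_i$ and $1$. Antipodal cells meet only in $\{M=0\}$, which has codimension $r$. So by Lemma \ref{lem:flat},
\[
P(\OO)=P_x(\OO)=I_x^\R(V_0),
\]
and (\ref{eq:value}) follows from Lemma \ref{lem:expansion}.

\medskip
\emph{For the rest of this work, $\Omega$ is a $k$-bubble with $V(\Omega)=V_0$ and $P(\Omega)\le P(\OO)$.} We must show that it is congruent to $\OO$.

\section{The centers form a cross-polytope}\label{sec:centers}

\subsection{Cells are close to balls}

\begin{lemma}\label{lem:balls}
We have $\sum_{1\le i<j}\H^{n-1}(\Sigma_{ij})\lesssim g$ and $P(\Omega_i)-n\omega\lesssim g$. There are unit balls $B^i$, with centers $o_i$, such that $|\Omega_i\triangle B^i|\lesssim0.931^n\omega$.
\end{lemma}
\begin{proof}
Apply (\ref{eq:chain}) and Lemma \ref{lem:expansion} to the admissible configuration with all $\sigma_{ij}=1-\frac1n$. Since $P(\Omega)\le kn\omega$, the first assertion follows. The second follows since $\sum_{i\ge1}P(\Omega_i)=P(\Omega)+\sum_{1\le i<j}\H^{n-1}(\Sigma_{ij})$ and $P(\Omega_i)\ge n\omega$. The third is the Figalli--Maggi--Pratelli inequality.
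\end{proof}

\subsection{A sum over pairs}

We work at height $t=T$, a sufficiently large absolute constant. The $\mu_X$-measure of $B^i$ is $\beta(\kappa_i^B)$, where
\[
\kappa_i^B=\frac{|z-o_i|^2+T^2-1}{2T}.
\]
Suppose that $\sigma_{0i}=\sigma_{0j}=1$ and $\sigma_{ij}=\sigma$. The derivative of $-\EE\min(\xi_i(Y)-\kappa_i,\xi_j(Y)-\kappa_j)_+$ in $\sigma$ is
\begin{equation}\label{eq:A}
A(\kappa_i,\kappa_j;\sigma):=\frac1{2\pi}\int_{(\kappa_i+\kappa_j)/\sqrt{4-\sigma^2}}^\infty\Big(1+\frac{\kappa_{ij}^2}{\sigma^2}+y^2\Big)^{-n/2}dy .
\end{equation}
Indeed, with $Z$ in place of $Y$ this derivative is the Gaussian length of the ray $\{\xi_i-\kappa_i=\xi_j-\kappa_j>0\}$ in the plane, by the heat equation, and averaging over $s$ gives (\ref{eq:A}). The quantity $\avg{A(\kappa_i^B,\kappa_j^B;\sigma)}{T}$ depends only on $\sigma$ and $d_{ij}:=|o_i-o_j|$. We denote it by $H(\sigma,d_{ij})$.

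\begin{lemma}\label{lem:H}
For $1-\frac1n\le\sigma\le\frac32$, the ratio $H(\sigma,d)/|g'(\sigma)|$ is at most $e^{-cn(d-\sigma)}+e^{-cn}$ if $d\ge\sigma$, and at least $(1-e^{-cn})\,e^{cn(\sigma-d)}$ if $d\le\sigma$.
\end{lemma}
\begin{proof}
Let first $d=\sigma$, and consider the two unit balls divided by a flat wall, whose area is $|g'(\sigma)|$. For this $2$-bubble, $I(v)\le p$ for all nearby tensions of the wall, with equality at tension $\sigma$ by Lemma \ref{lem:flat}. Differentiating in the tension,
\[
A(\kappa_i^B,\kappa_j^B;\sigma)=\frac1{m|\S^n|}\int_{\text{wall}}\lambda_X^m .
\]
So $H(\sigma,\sigma)=|g'(\sigma)|$. Placing the centers at $\pm\frac d2e_1$, we see from (\ref{eq:tail}) that the region $|z|>2T$ contributes a negligible fraction.

For general $d$ we have $\kappa_i^B+\kappa_j^B=(|z|^2+d^2/4+T^2-1)/T$ and $|\kappa_{ij}^B|=d|z_1|/T$. So $A$ decreases in $d$ at every $z$. When $|z|\le2T$ and $d\le2$, the bound $\int_{y_0}^\infty(a+y^2)^{-n/2}dy\le(a+y_0^2)^{1-n/2}/((n-2)y_0)$ shows that $\partial\log A/\partial(d^2)\le-cn$. Both assertions follow.
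\end{proof}

\begin{proposition}\label{prop:pairs}
For every admissible configuration $x$,
\[
\sum_{1\le i<j}\Phi(\sigma_{ij},d_{ij})\le r+e^{-cn},\qquad\text{where}\quad\Phi(\sigma,d):=\frac1g\int_1^\sigma\big(|g'(s)|-H(s,d)\big)\,ds .
\]
\end{proposition}
\begin{proof}
Let $\triangle$ be the regular simplex with all tensions equal to $1$, and let $\kappa=\kappa(v(z,T))$ be optimal for $\triangle$. Put $\kappa_*:=\min_{i\ge1}\kappa_i$. Since $\beta(\kappa_*)\le\sum v_i\lesssim(2/T)^n$, we have $\kappa_*\ge T/3$. Also $\kappa_i^B\ge T/3$.

\smallskip
\emph{Step 1.} We claim that, for some $c_1>0$ independent of $T$,
\begin{equation}\label{eq:close}
\avg{\,|h(\kappa_i)-h(\kappa_i^B)|\,}{T}\lesssim e^{-3c_1n}\omega .
\end{equation}
Let $b_i=\beta(\kappa_i^B)$. Then $\avg{I_1(b_i)}{T}=n\omega$, and by (\ref{eq:tail}) all but a negligible fraction of this comes from $|z-o_i|\le2T$, where $I_1(b_i)\lesssim b_i$. By concavity, $I_1(v_i)\ge I_1(b_i)\min(1,v_i/b_i)$. Since $\int|v_i-b_i|\,dz\le|\Omega_i\triangle B^i|$, it follows that $\avg{(I_1(b_i)-I_1(v_i))_+}{T}/\omega$ is negligible. As $\avg{I_1(v_i)}{T}\le P(\Omega_i)$, Lemma \ref{lem:balls} shows that $\avg{|I_1(b_i)-I_1(v_i)|}{T}/\omega$ is negligible too.

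Next, $0\le\beta(\kappa_i)-v_i\le k\beta(2\kappa_*/\sqrt3)$. By subadditivity of $I_1$, for large $T$,
\[
0\le h(\kappa_i)-I_1(v_i)\le k\,h(2\kappa_*/\sqrt3)\lesssim0.87^nh(\kappa_*).
\]
In particular $h(\kappa_*)\le2\max_iI_1(v_i)$, so that $\avg{h(\kappa_*)}{T}\lesssim\omega$. This proves (\ref{eq:close}).

\smallskip
\emph{Step 2.} We claim that, uniformly for $1-\frac1n\le\sigma\le\frac32$,
\begin{equation}\label{eq:AH}
\avg{A(\kappa_i,\kappa_j;\sigma)}{T}=H(\sigma,d_{ij})+O(e^{-cn}g).
\end{equation}
By (\ref{eq:A}) and $\kappa_i+\kappa_j\ge2\sqrt{\kappa_i\kappa_j}$,
\[
A(\kappa_i,\kappa_j;\sigma)\lesssim(3/4)^{n/2}e^{Cn/T^2}\sqrt{h(\kappa_i)h(\kappa_j)},
\]
with $C$ independent of $T$, and likewise for $\kappa^B$. Let $Z_l$ be the set where $|h(\kappa_l)/h(\kappa_l^B)-1|>e^{-c_1n}$. By (\ref{eq:close}), $\avg{(h(\kappa_l)+h(\kappa_l^B))1_{Z_l}}{T}\lesssim e^{-2c_1n}\omega$. By Cauchy--Schwarz, $Z_i\cup Z_j$ contributes $\lesssim e^{(C/T^2-c_1)n}g$ to either side of (\ref{eq:AH}).

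Outside $Z_i\cup Z_j$ we have $\kappa_l/\kappa_l^B=1+O(e^{-c_1n})$ for $l=i,j$. The two values of $A$ then have ratio $1+O(ne^{-c_1n})$, and the resulting error obeys the same bound. We fix $T$ so that $C/T^2<c_1/2$.

\smallskip
\emph{Step 3.} For non-negative numbers $a_i$, the difference $\max a_i-\sum a_i+\sum_{i<j}\min(a_i,a_j)$ lies between $0$ and $\sum_{i<j<l}\min(a_i,a_j,a_l)$. Use $\kappa$ as a competitor for $x$, and apply this to $a_i=(\xi_i-\kappa_i)_+$. Indicating the configuration by a subscript, we get
\[
I_x(v)-I_\triangle(v)\le F_x(\kappa)-F_\triangle(\kappa)\le\sum_{1\le i<j}\int_1^{\sigma_{ij}}A(\kappa_i,\kappa_j;s)\,ds+0.83^nh(\kappa_*).
\]
By (\ref{eq:chain}), $P(\Omega)\ge J_\triangle(T)$ and $J_x(T)\ge I_x^\R(V_0)$. With (\ref{eq:AH}) and Lemma \ref{lem:expansion}, this gives
\[
P(\Omega)\ge kn\omega-\tbinom k2g+g\sum_{1\le i<j}\Phi(\sigma_{ij},d_{ij})-e^{-cn}g .
\]
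Comparing with (\ref{eq:value}) concludes the proof.
\end{proof}

\subsection{Linear algebra}

\begin{proposition}\label{prop:centers}
After an isometry and a relabeling, $o_i$ is negligibly close to the point $x_i$ of Definition \ref{def:orthoplex}. Consequently, $|\Omega_i\triangle\OO_i|/\omega$ is negligible.
\end{proposition}
\begin{proof}
Put $a_{ij}:=n(d_{ij}-1)$, and call a pair \emph{far} if $a_{ij}\ge\log^2n$. From $|g'(\sigma)|\propto(1-\sigma^2/4)^{m/2}$ we get $|g'(\sigma)|\ge cng$ for $|\sigma-1|\le\frac1n$, and $g(\sigma)\le e^{-cn(\sigma-1)}g$ for $\sigma\ge1$. Lemma \ref{lem:H} thus offers three choices of tension for a pair with $a=a_{ij}$:
\begin{enumerate}[(a)]
\item $\sigma=1+\operatorname{sign}(a)\min(|a|,1)/(20n)$ gives $\Phi\ge c\min(a^2,1)-e^{-cn}$, and even $\Phi>2n$ if $a\le-\log^2n$.
\item For a far pair, $\sigma=1+\log^2n/(2n)$ gives $\Phi\ge1-n^{-2}$.
\item If $d_{ij}\ge1.4$, then $\sigma=1.1$ gives $\Phi\ge1-e^{-cn}$.
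\end{enumerate}
These tensions come from an admissible configuration whenever the matrix with off-diagonal entries $\sigma_{ij}^2-1$ and zero diagonal has operator norm less than $1$. This is so if we use (b) for at most $r+1$ pairs, or else (c) for a family of disjoint pairs, and (a) for all the rest. By Proposition \ref{prop:pairs}, the number $n_f$ of far pairs is at most $r$, all other pairs have $|a_{ij}|\le\log^2n$, and
\[
\sum_{\text{not far}}\min(a_{ij}^2,1)\le C(r-n_f+1).
\]

Write $(d_{ij}^2)=\mathbf{1}\mathbf{1}^T-\Id+N+E$, where $N$ is supported on the far pairs and $E$ on the other pairs. Then $\eta:=\|E\|\le Cn^{-1}\log^2n\,\sqrt{r-n_f+1}=o(1)$. On $\mathbf{1}^\perp$, the form $\Id-N-E$ is twice the Gram form of $k$ points in $\R^n$. So it is positive semi-definite, with a kernel of dimension at least $r-1$. By interlacing, $N$ has at least $r-1$ eigenvalues $\ge1-\eta$, and at most one eigenvalue $>1+\eta$.

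The number of positive eigenvalues of $N$ is at most the size of any vertex cover of the graph of far pairs. Hence $n_f\ge r-1$, and $\eta\le Cn^{-1}\log^2n$. The edges of a connected graph can be grouped into adjacent pairs with at most one left over, so a component with $e\ge2$ edges has a vertex cover of size at most $2e/3$. Such components therefore contain at most three edges in total, and account for at most two positive eigenvalues. It follows that there are at least $r-4$ isolated edges $ij$ with $|N_{ij}-1|\le\eta$.

Let $w$ be the uniform probability vector on their endpoints, and let $o=\sum w_io_i$. The vector $w':=(N+E-\Id)w$ satisfies $|w'|\le2\eta|w|\le C\eta/\sqrt r$. We have $|o_j-o|^2=\frac12+\eps_j$ with $\eps_j=w'_j-\frac12\scalar{w,w'}$, so that $|\eps|\le C\eta\sqrt n/r$. Consequently
\[
2\big(\scalar{o_i-o,o_j-o}\big)_{ij}=\Id-N-E+\eps\mathbf{1}^T+\mathbf{1}\eps^T
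\]
is within $C\eta n/r\le C/\log n$ of $\Id-N$ in operator norm. This matrix has rank at most $n=k-r$. So $N$ has $r$ eigenvalues equal to $1+O(\eta n/r)$. By the vertex cover bound, the far pairs are exactly $r$ disjoint edges, and $d_{ij}^2=2+O(\eta n/r)$ on each of them.

We may now use (c) on the far pairs and (a) elsewhere. Proposition \ref{prop:pairs} shows that $\eta$ is negligible. So the Gram matrix of the $o_i-o$ is negligibly close to that of the $x_i$, as required.
\end{proof}

\section{Stability of the weighted inequality}\label{sec:stability}

From now on $x$ is the configuration of Definition \ref{def:orthoplex}. Let $\mathcal{A}$ be the total area of the interfaces of $\Omega$ between antipodal cells, and put $\delta:=P_x(\Omega)-P(\OO)$. By (\ref{eq:chain}) and Lemma \ref{lem:balls},
\begin{equation}\label{eq:delta}
0\le\delta\le(\sqrt2-1)\,\mathcal{A}\lesssim g .
\end{equation}
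Moving one ball costs exponentially little, so $\delta$ cannot control the gap everywhere with a polynomial constant. It does so near the singular set $\{M=0\}\subset B_{0.71}$.

\subsection{The gap}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $q_1,\ldots,q_k$ be negligibly close to the centers of $\OO$. Suppose that for adjacent pairs, their squared distances differ from those of the centers by at most $\eta$. Then they are within distance $\lesssim\eta$ of a congruent copy of the centers.
\end{lemma}
\begin{proof}
Linearizing at the nearest congruent copy and absorbing the negligible errors, it is enough to prove the infinitesimal statement at $(x_i)$. Let $|\scalar{x_i-x_j,w_i-w_j}|\le\eta$ for adjacent $i,j\ge1$. Write the displacement of $\pm e_l/\sqrt2$ as $a_l\pm b_l$ for $l\le r$, and that of $e_l/\sqrt2$ as $b_l$ for $l>r$. Subtract a translation so that $\scalar{a_l,e_l}=0$ for $l\le r$ and $\scalar{b_l,e_l}=0$ for $l>r$.

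Now add and subtract the inequalities belonging to different signs. First, $\scalar{b_l,e_l}+\scalar{b_{l'},e_{l'}}=O(\eta)$ for distinct $l,l'\le r$, and so each $\scalar{b_l,e_l}$ is $O(\eta)$. Then all $\scalar{a_l,e_{l'}}$ and all $\scalar{b_l,e_{l'}}+\scalar{b_{l'},e_l}$ are $O(\eta)$. So $w$ is within $\lesssim\eta$ of an infinitesimal rotation.
\end{proof}

\begin{proposition}\label{prop:gap}
After moving $\Omega$ by an isometry negligibly close to the identity, its gap relative to $\OO$ satisfies
\[
\int_{B_{0.8}}\gamma\,dy\lesssim\delta,\qquad\int_{\R^n}\gamma\,dy\lesssim0.85^{-n}\delta,\qquad|\{\gamma\ge1/n\}|\lesssim\delta .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: choice of a conformal metric.} By (\ref{eq:chain}), $0\le J_x-P(\OO)\le\delta$. Testing (\ref{eq:ODE}) with a bump function gives $\int_{n^3/2}^{4n^3}\avg{D}{t}dt\lesssim\delta$. Testing the inequality $R\le(n+1-\Delta)D$ in the same way gives $\int_{n^3}^{2n^3}\avg{R}{t}dt\lesssim\delta$. Fix $t\in[n^3,2n^3]$ with $\avg{D+R}{t}\lesssim\delta$. By Markov's inequality, (\ref{eq:tail}) and Proposition \ref{prop:centers}, there is a point $X=(z,t)$ with $|z|\le2t$ at which, with $\lambda:=\lambda_X(0)\asymp1$,
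\begin{equation}\label{eq:goodX}
D+R\lesssim\lambda^n\delta/\omega,\qquad\mu_X(\Omega_i\triangle\OO_i)\le e^{-cn}\lambda^n .
\end{equation}
On $B_{10}$, the density of $\mu_X$ is $\asymp\lambda^n/\omega$.

\smallskip
\emph{Step 2: Voronoi systems.} A \emph{system} is a tuple of functions
\[
\psi_0=0,\qquad\psi_i(y)=\frac{b_i}{2\varrho_i}\,(\varrho_i^2-|y-q_i|^2),
\]
with cells $U_i(\psi):=\{\psi_i=\max_j\psi_j\}$. The system of $\OO$ is $\psi_i^\OO=u(f_i-f_0)$, and has $b_i=1$. We may also write $\lambda_X\psi_i=\scalar{\cc_i,\zeta_X}-\kappa_i$. Near $\psi^\OO$, the distances defined by the parameters $(b,\varrho,q)$ and $(\cc,\kappa)$ agree up to polynomial factors. We have $b_i^2=|\cc_i|^2-\kappa_i^2$, $\mu_X\{\psi_i>0\}=\beta(\kappa_i/b_i)$, and
\begin{equation}\label{eq:invariant}
|\cc_i-\cc_j|^2-\kappa_{ij}^2=b_i^2+b_j^2-b_ib_j\,\frac{\varrho_i^2+\varrho_j^2-|q_i-q_j|^2}{\varrho_i\varrho_j}.
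\end{equation}
In a neighborhood of $\psi^\OO$ of polynomial size, the three functions
\begin{equation}\label{eq:overlaps}
\frac{|\{\psi_i>0\}\setminus U_i(\psi)|}{\omega},\qquad\frac{\mu_X(\{\psi_i>0\}\setminus U_i(\psi))}{\lambda^n},\qquad\frac{\beta(\kappa_i)-\PP(Y\in A_i(\kappa))}{\lambda^n}
\end{equation}
have Lipschitz constants $\lesssim0.87^n$. For the first two, the moving boundaries are pieces of spheres or hyperplanes inside the lenses $\{\psi_i\ge0,\psi_j\ge0\}$, and each lens lies in a ball of radius $0.87$. For the third, they are pieces of hyperplanes inside the double overlaps $\{\xi_i\ge\kappa_i,\xi_j\ge\kappa_j\}$, and $\lambda\kappa_i=1+O(1/n)$. By Lemma \ref{lem:flat}, the second and third functions agree on congruent copies of $\OO$.

\smallskip
\emph{Step 3: fitting a system to $\Omega$.} Let $\psi^*$ be the system with parameters $\kappa=\kappa(v(X))$ and $\cc=-\nabla\kappa=L^{-1}\nabla v$. By (\ref{eq:overlaps}), $L$ is a negligible relative perturbation of the diagonal matrix with entries $|\beta'(\kappa_i)|\asymp\lambda^n$. So (\ref{eq:scores}), (\ref{eq:goodX}) and the inverse function theorem show that $\psi^*$ is negligibly close to $\psi^\OO$. Let $\eta$ be its distance from the nearest congruent copy of $\psi^\OO$. After an isometry, this copy is $\psi^\OO$.

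The same description of $L$ gives $L_{0i}\gtrsim\lambda^n$. For adjacent $i,j\ge1$, the half-hyperplane $\{\xi_i-\kappa_i=\xi_j-\kappa_j\ge0\}$ has $\rho$-area $\asymp(3/4)^{n/2}\lambda^n$. Its part outside $A_i\cap A_j$ lies in triple overlaps, so $L_{ij}\gtrsim0.86^n\lambda^n$. With $d=n+1$, the region $|y|>n^{10}$ contributes at most $(C/n^{10})^n$ to these integrals. Hence (\ref{eq:R}) and (\ref{eq:goodX}) give
\begin{equation}\label{eq:strain}
|s_{ij}|\lesssim\eps:=\sqrt{\delta/(0.85^n\omega)}\qquad\text{for all adjacent }i,j\ge0 .
\end{equation}
In particular $|b_i-1|\lesssim\eps$.

Put $\eps_1:=\eps+0.87^n\eta$. Since $v_i=\PP(Y\in A_i(\kappa))$, Step 2 shows that $|\mu_X(U_i(\psi^*))-v_i|/\lambda^n$ is both negligible and $\lesssim\eps_1$. By the inverse function theorem, we can change $\kappa$ by an amount obeying these two bounds, keeping $\cc$ fixed, to obtain a system $\psi'$ with $\mu_X(U_i(\psi'))=v_i$ for all $i$.

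Let $v'$ be the harmonic map associated with $U(\psi')$. Proposition \ref{prop:schwarz} for $v'$, and the definition of $D$ for $v$, give at $X$
\[
2\scalar{\cc,\nabla v'}-|\cc|_L^2\le|L^{-1}\nabla v'|_L^2\le mI(v)=2\scalar{\cc,\nabla v}-|\cc|_L^2+D .
\]
Let $\gamma':=\max_j\psi'_j-\psi'_i$ on $\Omega_i$. As $v'(X)=v(X)$, this says that $2n\int\lambda_X\gamma'\,d\mu_X\le D$. Therefore
\begin{equation}\label{eq:gap'}
\int_{B_{10}}\gamma'\,dy\lesssim\delta .
\end{equation}

\emph{Step 4: the system is nearly an orthoplex.} By (\ref{eq:gap'}), the bubbles occupy a volume $\lesssim\delta$ of $B_{10}\setminus B_3$. So they meet some sphere $\partial B_\varrho$, $3<\varrho<10$, in area $\lesssim\delta$. Transfer all of their parts outside $B_\varrho$ to the additional cell of Lemma \ref{lem:new}, which is permitted by Lemma \ref{lem:balls}. No tension increases, so that lemma and (\ref{eq:chain}) give
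\begin{equation}\label{eq:far}
|\R^n\setminus(\Omega_0\cup B_{10})|\lesssim\delta .
\end{equation}

For $a\le1/n$, the set $\{0<\gamma'\le a\}$ lies in slabs of width $Ca$ around spheres and hyperplanes, inside balls of radius $1+C/n$. So it has volume $\lesssim a\omega$. Taking $a=\sqrt{\delta/\omega}$ and using (\ref{eq:gap'}) and (\ref{eq:far}), we get $|\Omega_i\triangle U_i(\psi')|\lesssim\eps\omega$. Since $|\Omega_i|=|\OO_i|$, the first Lipschitz bound in (\ref{eq:overlaps}) shows that the radii of $\psi'$, and hence those of $\psi^*$, are within $\lesssim\eps_1$ of those of $\OO$.

By (\ref{eq:invariant}) and (\ref{eq:strain}), the same is true of the distances between adjacent centers. Lemma \ref{lem:rigid} gives $\eta\lesssim\eps_1=\eps+0.87^n\eta$, whence $\eta\lesssim\eps$.

\smallskip
\emph{Step 5: conclusion.} Let $a:=\max_i\sup_{B_{10}}|\psi'_i-\psi_i^\OO|$, which is negligible and $\lesssim\eps$. On $B_{10}$, either $u\gamma\le2\gamma'$ or $u\gamma\le4a$. The set $\{0<u\gamma\le4a\}$ has volume $\lesssim a\omega$, and its part inside $B_{0.8}$ has volume $\lesssim0.8^na\omega$. The three assertions follow from (\ref{eq:gap'}) and (\ref{eq:far}).
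\end{proof}

\subsection{The excess}

\begin{corollary}\label{cor:excess}
$\E(B_{0.75})\lesssim\delta$.
\end{corollary}
\begin{proof}
Let $t=0.001$. By Theorem \ref{thm:weighted}, $p-I(v)\ge0$ and $\avg{p-I(v)}{t}\le\delta$. Integrate (\ref{eq:excess}) over $|z|\le0.77$, where $\ell\le2X_0\le C$. For $y\in B_{0.75}$, this range carries at least half of $\int\lambda_X(y)^mdz$, by (\ref{eq:tail}). The integral of $\lambda_X(y)^n/|\S^n|$ over this range is always at most $1$, and is at most $10^{-n}$ when $|y|\ge0.8$. Thus
\[
\E(B_{0.75})\lesssim\delta+\int_{B_{0.8}}\gamma+10^{-n}\int\gamma\lesssim\delta .\qedhere
\]
\end{proof}

\section{Antipodal cells have no interface}\label{sec:contact}

We identify $\R^n\cup\{\infty\}$ with $\S^n$ by means of $\theta$, and extend $f_i$ and $M$ to $\R^{n+1}$ by homogeneity. Put
\[
w(\theta):=\big(\theta_1,\ldots,\theta_r,(\theta_{r+1})_+,\ldots,(\theta_{n+1})_+\big),\qquad\nu:=w/|w| .
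\]
Then $M=\|w\|_\infty/\sqrt2$. If $r'\ge r$ coordinates of $w$ are non-zero, then
\begin{equation}\label{eq:divnu}
\dv\nu=\frac{r'-1}{|w|}\ge\frac{\sqrt r}{2M}.
\end{equation}
For a $0$-homogeneous field $U$, the spherical divergence of its tangential part is $\dv U-n\scalar{U,\theta}$. The fields used below are bounded, and are locally Lipschitz with integrable gradient outside $\{M=0\}$. That set has codimension $r$, so a cutoff justifies the divergence theorem. Euclidean area corresponds to the weight $u^m$ on $\S^n$, and on $B_{11}$ we have $c\le u\le C$ and $|\nabla u^m|\le Cnu^m$.

\subsection{Two Hardy inequalities}

The first is proved by a paired calibration \cite{LM}, in the spirit of \cite{Brakke}.

\begin{lemma}\label{lem:hardy}
$\displaystyle\sum_{i\ge1}\int_{\Omega_i\cap\{f_i\le M/2\}}\frac{dy}M\lesssim\delta$.
\end{lemma}
\begin{proof}
Outside $B_{0.74}$ we have $M\ge f_0\ge c$, so there the bound follows from the last assertion of Proposition \ref{prop:gap}. To treat $B_{0.74}$, put
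\[
t_i:=1-\frac{(f_i)_+}{M}\in[0,1],\qquad U_i:=-t_i^2\,x_i-\tfrac15t_i\,\nu\qquad(0\le i\le k).
\]
We claim that $|(x_i+U_i)-(x_j+U_j)|\le\sigma_{ij}$. For an antipodal pair, one of $t_i,t_j$ equals $1$, and the norm is at most $1/\sqrt2+1/5$. For an adjacent pair, $x_i\perp x_j$ and $\scalar{(1-t_i^2)x_i,\nu}=q(t_i)M/|w|$, where $q(t)=(1-t^2)(1-t)$. Since $|q'|\le4/3$ and $M/|w|\le1/\sqrt2$, the squared norm is at most
\[
1-\tfrac12(t_i^2+t_j^2)+\big(\tfrac1{25}+\tfrac25\big)(t_i-t_j)^2\le1 .
\]
Thus the density of $\E$ on $\Sigma_{ij}$ is at least $\scalar{U_j-U_i,\n_{ij}}$.

The function $t_i$ is constant along $\nu$, and $\scalar{x_i,\nabla t_i}=-1/(2M)$ where $0<t_i<1$. So (\ref{eq:divnu}) gives
\[
-\dv U_i\ge\Big(\frac{\sqrt r}{10}-1\Big)\frac{t_i}M\ge\frac{t_i}M .
\]
Let $\chi$ be a cutoff which equals $1$ on $B_{0.74}$ and is supported in $B_{0.75}$. Apply the divergence theorem on $\S^n$ to $\chi^2u^mU_i$ over $\Omega_i$, and sum over $i$:
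\[
\sum_i\int_{\Omega_i}\chi^2\frac{t_i}M\,dy\le C\,\E(B_{0.75})+Cn\sum_i\int_{\Omega_i}\chi\,t_i\,dy .
\]
Now $Cn\chi t_i\le\chi^2t_i/(2M)+C^2n^2Mt_i$, and $Mt_i\le\gamma$ on $\Omega_i$. Proposition \ref{prop:gap} and Corollary \ref{cor:excess} conclude the proof.
\end{proof}

\begin{lemma}\label{lem:cheeger}
If $W\subset\R^n$ and $|W|\le\omega$, then $\displaystyle P(W)\ge c\sqrt r\int_{W\cap B_{10}}\frac{dy}M$.
\end{lemma}
\begin{proof}
Apply the divergence theorem on $\S^n$ to $\chi u^m\nu$, where $\chi$ equals $1$ on $B_{10}$ and is supported in $B_{11}$. By (\ref{eq:divnu}), the right-hand side is at most $P(W)+Cn|W|$. By the isoperimetric inequality, $n|W|\le P(W)$.
\end{proof}

\subsection{Concluding that the orthoplex bubble is uniquely minimizing}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $a\in[\frac14,\frac12]$, let
\[
W(a):=\bigcup_i\,\big(\Omega_i\cap\{f_i<aM\}\big),\qquad S(a):=\sum_i\H^{n-1}\big(\Omega_i\cap\{f_i=aM\}\big),
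\]
where $i$ ranges over the indices which have an antipode.

We first check that $|W(a)|\le0.95^n\omega$. On $B^i$, up to negligible errors, $uf_j=\scalar{x_j,y}$ for $j\ge1$ and $f_0\le f_i$. So a point of $B^i$ with $f_i<M/2$ satisfies, up to such errors, $\scalar{x_i-x_j/2,y}\le0$ for some $j\ge1$. Each of these half-spaces is at distance more than $0.6$ from $o_i$, and hence meets $B^i$ in volume at most $0.8^n\omega$. The bound follows from Lemma \ref{lem:balls}.

Transfer $W(a)$ to the additional cell of Lemma \ref{lem:new}, and call the resulting cluster $\Omega^a$. What remains of two antipodal cells can meet only in $\{M=0\}$. For almost every $a$, the only new interfaces are the cuts, of total area $S(a)$. The boundary of $W(a)$ has tension $0.99$, and all other interfaces of $\Omega^a$ have tension $1$. Almost every point of a former antipodal interface either lies on $\partial^*W(a)$ or no longer lies on an interface. By (\ref{eq:chain}) and Lemma \ref{lem:new},
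\[
P(\OO)\le P_{x^+}(\Omega^a)\le P(\Omega)+S(a)-0.01\max\big(P(W(a)),\mathcal{A}\big).
\]
Since $P(\Omega)\le P(\OO)$,
\begin{equation}\label{eq:cut}
S(a)\ge c\,\big(P(W(a))+\mathcal{A}\big).
\end{equation}

Now put
\[
Q(a):=\int_{W(a)\setminus W(1/4)}\frac{dy}M .
\]
The domain of integration lies in $B_{10}$, because $f_i\ge f_0/4$ on it. There $|\nabla(f_i/M)|\le C/M$, so the coarea formula gives $S(a)\le CQ'(a)$ almost everywhere. By (\ref{eq:cut}) and Lemma \ref{lem:cheeger}, the non-decreasing function $Q$ satisfies $Q'\ge c\,(\sqrt r\,Q+\mathcal{A})$. Integrating, and using Lemma \ref{lem:hardy} and (\ref{eq:delta}),
\[
\frac{e^{c\sqrt r}-1}{\sqrt r}\,\mathcal{A}\ \le\ Q(1/2)\ \le\ n^C\delta\ \le\ n^C\mathcal{A}.
\]
As $r\ge\log^3n$ and $n$ is large, this forces $\mathcal{A}=0$. Then $\delta=0$, and Proposition \ref{prop:gap} gives $\gamma=0$ almost everywhere. In other words, $\Omega=\OO$ up to null-sets.
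\end{proof}

\end{document}
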